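# Sharp moduli of continuity of the SRB measure for transversal families of smooth unimodal maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f_t$ be a smooth family of nondegenerate unimodal maps with negative Schwarzian derivative, and let $\mu_t=\phi_t\,dx$ be the SRB measure at a Collet–Eckmann parameter. Baladi, Benedicks and Schnellmann bounded $|\int A\,d\mu_s-\int A\,d\mu_t|$ by $|s-t|^{1/2}|\log|s-t||^\Gamma$, for $\Gamma>4$ and $1/2$-Hölder $A$, when $s$ lies in a set of density one at $t$. We find the optimal modulus at almost every transversal Collet–Eckmann parameter $t$.

*Upper bounds:* For every Hölder observable, the logarithmic factor can be replaced by $\omega(|s-t|)$, where
$$\omega(h)\asymp 2^{\log^*(1/h)-\log^*\log^*(1/h)}$$
grows more slowly than any iterate of the logarithm. Moreover, $\|\phi_s-\phi_t\|_{L^1}\le C|s-t|^{1/2}|\log|s-t||$.

*Lower bounds:* Both estimates are optimal up to constants, the first one even for $C^\infty$ observables. In particular, Whitney–Hölder continuity of exponent exactly $1/2$, and hence linear response, fails at almost every stochastic parameter of the logistic family.

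## 1. Introduction and statement of results

An SRB measure describes the time averages along the orbits of a set of points of positive Lebesgue measure. If the maps $f_t$ of a smooth family have unique SRB measures $\mu_t$ for many parameters, one may ask how regular the function
$$R_A(t)=\int A\,d\mu_t$$
is, for a given observable $A$. For uniformly hyperbolic attractors it is differentiable [R1], a property known as linear response. For piecewise expanding unimodal maps it has modulus of continuity $h|\log h|$ [K]. Differentiability then depends on tangency to the topological class [BS1], and in transversal families the difference quotients obey a central limit theorem [LS].

For smooth unimodal maps, linear response holds within suitable topological classes [R2, BS2]. In transversal families even continuity requires restricting the parameter set [Th]. Baladi, Benedicks and Schnellmann [BBS, Theorem 1.2] found a positive measure set of parameters $t$ such that, for $\Gamma>4$ and for $s$ in a set having $t$ as a density point,
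$$|R_A(s)-R_A(t)|\le C\|A\|_{C^{1/2}}|s-t|^{1/2}|\log|s-t||^{\Gamma}.\tag{1.1}$$
They also proved a lower bound of order $|s-t|^{1/2}$ along a sequence when $t$ is a mixing transversal Misiurewicz–Thurston parameter. They asked whether the logarithmic factor in (1.1) can be suppressed, and conjectured that lower bounds hold under more generic recurrence. Later work studied fractional susceptibility functions at Misiurewicz parameters [BS3, Se] and used [BBS] to prove an invariance principle in the parameter [ABP]. We know of no improvement of (1.1), and of no lower bound at typical parameters.

We show that at typical parameters the factor cannot be suppressed, and we determine its order. Writing $\exp^{\circ d}$ for the $d$-th iterate of the exponential, set
$$\omega(h)=2^{d(h)},\qquad d(h)=\min\{d\ge1:\exp^{\circ d}(d)\ge 1/h\}.$$
If $\log^*x$ is the number of logarithms needed to bring $x$ down to at most $1$, then $d(h)=\log^*(1/h)-\log^*\log^*(1/h)+O(1)$. The optimal modulus is $h^{1/2}\omega(h)$ for Hölder observables, and $h^{1/2}|\log h|$ for the densities in $L^1$.

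Here is the mechanism. As in [BBS], we compare $f_s$ and $f_t$ during the period in which an orbit follows the critical orbit. This can be done outside a neighbourhood $H$ of the critical point of size $|s-t|^{1/2}$. We do not perturb the spectrum of a tower operator. Instead, an exact identity reduces $R_A(s)-R_A(t)$ to the behaviour on $H$ of the solutions of $\Psi-\Psi\circ f=A-\int A\,d\mu$ for the two maps. If $H$ is folded $d$ times while it grows to length $e^{-2^d}$, its image needs about $2^d$ further iterates to equidistribute. Polynomial recurrence makes the scales of successive folds a tower of exponentials, which gives $\omega$. Conversely, a typical critical orbit realises such towers infinitely often, and ends them near a prescribed periodic orbit.

The statements are given below. Section 2 defines the good parameters and an induced map. Section 3 contains the key oscillation estimate for $\Psi$. The upper bounds are proved in Section 4 and the lower bounds in Section 5. The two appendices contain the spectral theory of the induced map and two Borel–Cantelli arguments.

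### 1.1. Setting

**Definition 1.1.** Let $I=[0,1]$ and let $\mathcal E$ be a compact interval. A *smooth family* is a $C^2$ map $\mathcal E\ni t\mapsto f_t\in C^3(I,I)$, bounded in $C^4$, with the following properties. Each $f_t$ has negative Schwarzian derivative and a single critical point $c\in(0,1)$, independent of $t$. Moreover $f_t''(c)<0$, $f_t(0)=f_t(1)=0$ and $f_t'(0)>1$.

This is the setting of [BBS], without the factorisation $\partial_tf_t=X_t\circ f_t$. The condition $f'_t(0)>1$ is implicit there, since all periodic orbits of a Collet–Eckmann map are taken to be repelling. Put
$$c_n=f_t^n(c),\qquad \delta_n=|c_n-c|,\qquad D_n=|(f_t^{n-1})'(c_1)|,\qquad v_t=\partial_tf_t.$$
We write $c_n(s)$, $D_n(s)$ for a parameter $s$ other than $t$. The parameter $t$ is *Collet–Eckmann* if $\liminf\frac1n\log D_n>0$. Then $f_t$ has a unique absolutely continuous invariant probability $\mu_t=\phi_t\,dx$. Let $\mathcal T$ be the set of Collet–Eckmann parameters in the interior of $\mathcal E$ which are *transversal*, meaning that
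$$\mathcal J_t:=\sum_{j\ge1}\frac{v_t(c_{j-1})}{(f_t^{j-1})'(c_1)}\ne0 .$$
If $\mathcal T$ is nonempty, it has positive measure [GS].

### 1.2. Optimal Whitney regularity

**Theorem 1.2 (Upper bounds).** *For a smooth family there are compact sets $\Delta_1\subset\Delta_2\subset\dots\subset\mathcal T$, whose union has full measure in $\mathcal T$, with the following property. For each $K$, each $t\in\Delta_K$ and each $\theta\in(0,1]$, there is $C$ such that, for all $s\in\Delta_K$ with $0<|s-t|\le1/2$ and all $A\in C^\theta(I)$,*
$$|R_A(s)-R_A(t)|\le C\|A\|_{C^\theta}\,|s-t|^{1/2}\,\omega(|s-t|),\tag{1.2}$$
$$\|\phi_s-\phi_t\|_{L^1}\le C|s-t|^{1/2}\,|\log|s-t||.\tag{1.3}$$

Almost every point of $\Delta_K$ is a density point of $\Delta_K$, so each of these bounds strengthens (1.1).

**Theorem 1.3 (Lower bounds).** *For each $K$ and almost every $t\in\Delta_K$, the following hold.*

*(a) Let $A$ be Hölder. Assume that the mean of $A$ over some periodic orbit in $\operatorname{supp}\mu_t$ differs from $R_A(t)$. Then there are $\kappa>0$, a sign $\varsigma$ and positive numbers $h_d\to0$ such that*
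$$|R_A(s)-R_A(t)|\ge\kappa\,|s-t|^{1/2}\,\omega(|s-t|)$$
*for all $s\in\Delta_K$ satisfying $h_d\le\varsigma(s-t)\le2h_d$ for some $d$.*

*(b) There is $\kappa>0$ such that $\|\phi_s-\phi_t\|_{L^1}\ge\kappa|s-t|^{1/2}|\log|s-t||$ for all $s\in\Delta_K$ close enough to $t$.*

The hypothesis in (a) holds for an open dense set of $C^\infty$ observables. For these, at a density point of $\Delta_K$, no set of density one at $t$ allows $\omega$ to be replaced by $o(\omega)$ in (1.2).

Both theorems concern almost every parameter. We do not address the conjecture of [BBS] that (1.1) holds at *every* sufficiently slowly recurrent parameter.

### 1.3. The logistic family

For $f_t(x)=tx(1-x)$, $t\in[2,4]$, almost every stochastic parameter is Collet–Eckmann [AM1], and all Collet–Eckmann parameters in $(2,4)$ are transversal [Le]. So both theorems apply at almost every stochastic parameter. Call $t$ *mixing* if $f_t$ is topologically mixing on $[c_2,c_1]$.

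**Corollary 1.4 (The mean of the logistic map).** *The function $t\mapsto\int x\,d\mu_t$ is not $1/2$-Hölder on any positive measure set of mixing stochastic parameters.*

*Proof.* The mean $m$ satisfies $m=tm-t\int x^2d\mu_t<tm-tm^2$. Hence $m$ is smaller than the fixed point $1-1/t\in\operatorname{supp}\mu_t$. Apply Theorem 1.3(a) at a typical density point of the intersection of the given set with some $\Delta_K$, and use $\omega(h)\to\infty$. ∎

## 2. Preliminaries – Good maps – Inducing

We write $X\lesssim Y$ or $X=O(Y)$ for $|X|\le CY$, and $\asymp$ for two-sided bounds. Constants may depend on the family, on $K$ and on $\theta$. In Proposition 2.4 and in Sections 4 and 5, they may also depend on the base parameter $t$.

Fix $\Lambda\ge e$ with $|f_t'|\le\Lambda$ and $|\partial_tf_t^n|\le\Lambda^n$ for all $t$ and $n$. Let $\mathcal L_tg(x)=\sum_{f_ty=x}g(y)/|f_t'(y)|$ be the transfer operator.

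### 2.1. Classical tools

By $\operatorname{Var}g$ we mean the essential variation on $\mathbb R$ of $g$ extended by zero. Thus $2\|g\|_\infty\le\operatorname{Var}g$, and $\operatorname{Var}(1_Zg)\le\operatorname{Var}g$ for any interval $Z$.

Nondegeneracy gives, for every interval $V$ and $x\in\overline V$,
$$|f_t'(x)|\asymp|x-c|,\qquad |f_t(V)|\asymp|V|\,(|V|+|x-c|).\tag{2.1}$$

Suppose that $f_t^n$ is a diffeomorphism on an interval $T$. We use two consequences of the negative Schwarzian derivative [MS, Chapters II and IV].

*Minimum principle.* The sets $\{x\in T:|(f_t^n)'(x)|\ge a\}$ are intervals. So the variation of $1/|(f_t^n)'|$ on $T$ is at most twice its supremum, and
$$\operatorname{Var}\mathcal L_t^n(1_Tg)\le2\sup_T|(f_t^n)'|^{-1}\operatorname{Var}(1_Tg).\tag{2.2}$$

*Koebe principle.* Call $\operatorname{dist}(J,\partial T)/|J|$ the *space* of $J$ in $T$. If $f_t^nJ$ has space $\chi\ge1$ in $f_t^nT$, then $J$ has space at least $\chi/3$ in $T$, and the distortion of $f_t^n$ on $J$ is at most $4$.

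For a Collet–Eckmann map we also use the following standard facts [MS].

- All periodic orbits are repelling, and the critical orbit lies in $[c_2,c_1]$.
- The preimages of $c$ are dense.
- The forward images of any neighbourhood of $c$ cover $\operatorname{supp}\mu_t$.
- Derivatives grow uniformly exponentially along orbit segments which avoid a fixed neighbourhood of $c$ (Mañé's theorem).

Finally, components shrink exponentially [NP]: there are $C,\delta>0$ and $\lambda>1$ such that $|T|\le C\lambda^{-n}$ for every interval $T$ with $|f_t^nT|\le\delta$.

### 2.2. Uniform constants

**Definition 2.1 (Good parameters).** Let $\Delta_K$ be the set of $t\in\mathcal E$ satisfying the following conditions.

- **(G1)** $D_n\ge K^{-1}e^{n/K}$, $\ \delta_n\ge K^{-1}n^{-2}$ and $\operatorname{dist}(c_n,\partial I)\ge1/K$, for all $n\ge1$.
- **(G2)** $|T|\le Ke^{-n/K}|f_t^nT|^{1/K}$ for all intervals $T$ and all $n\ge0$ with $|f_t^nT|<1/K$.
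- **(G3)** $\log D_{n+1}-\sum_{j=1}^n\log^+\frac1{K\delta_j}\ge 2n/K-K$ for all $n\ge1$.
- **(G4)** $|\mathcal J_t|\ge1/K$ and $\operatorname{dist}(t,\partial\mathcal E)\ge1/K$.
- **(G5)** $\big\|\sum_{n=N}^{N'}\mathcal L_t^ng\big\|_1\le K(\|g\|_1+e^{-N/K}\operatorname{Var}g)$ for all $0\le N\le N'$ and all $g\in BV$ with $\int g=0$.
- **(G6)** $\phi_t(x)\le K\sum_{j\ge1}D_j^{-1/2}|x-c_j|^{-1/2}$ almost everywhere.

**Proposition 2.2 (Almost every parameter is good).** *The sets $\Delta_K$ are compact and increasing, and their union has full measure in $\mathcal T$.*

*Proof.* Each condition weakens as $K$ grows. Conditions (G1)–(G4) define a closed set. The left side of (G5) is lower semicontinuous in $t$, by duality with continuous functions. Under (G1), the right side of (G6) depends continuously on $t$ in $L^1$. So if $t_i\to t$ with $t_i\in\Delta_K$, every weak limit of $\mu_{t_i}$ is $f_t$-invariant and has a density obeying (G6). It therefore equals $\mu_t$. This proves compactness.

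By the Main Theorem of [GS], every $t\in\mathcal T$ is a density point of the parameters in $\mathcal T$ with $\inf_nn^2\delta_n>0$. By Tsujii's theorem ([Ts, Theorem 1], see also [AM2, Theorem 5.1]), every such parameter is a density point of the parameters satisfying
$$\lim_{\epsilon\to0}\limsup_{n\to\infty}\frac1n\sum_{j\le n,\ \delta_j<\epsilon}|\log\delta_j|=0 .$$
(The backward Collet–Eckmann hypothesis of that theorem holds by [NS].) By the Lebesgue density theorem, almost every $t\in\mathcal T$ has both properties. Fix such a $t$.

We have $c_1<1$, since otherwise $v_t(c)=v_t(1)=v_t(0)=0$ and $\mathcal J_t=0$. Hence (G1), (G3) and (G4) hold for large $K$. Condition (G2) follows from exponential shrinking at time $n+j$, where $j$ is maximal with $\Lambda^j|f_t^nT|\le\delta$. Proposition 2.4 below, which uses only (G1) and (G2), gives (G5) and (G6) after increasing $K$. ∎

### 2.3. Distortion estimates and the induced map

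We use the bound periods of [BC], measured as in [Ts] by the sums
$$S_n=\sum_{j=1}^{n-1}D_j/\delta_j,\qquad n\ge2 .$$

**Lemma 2.3 (Bound period).** *Assume (G1) and (G2) at $t$. There is $\eta=\eta(K)>0$ with the following property. Let $n\ge2$, $x\in I$ and $s\in\mathcal E$ satisfy $\varepsilon:=(x-c)^2+|s-t|\le2\eta/S_n$. Then, for $1\le k\le n$,*
$$\frac{(f_s^{k-1})'(f_sx)}{(f_t^{k-1})'(c_1)}=1+O(\varepsilon S_n)\in[\tfrac12,2],\tag{2.3}$$
$$|f_s^kx-c_k|\lesssim D_k\varepsilon\lesssim e^{-(n-k)/K},\qquad\text{and}\quad |f_s^kx-c_k|\le\delta_k/2\ \text{ if }k<n.\tag{2.4}$$
*Moreover, with $\zeta=\varepsilon S_n+e^{-n/(2K)}$,*
$$\frac{\partial_sf_s^n(x)}{(f_t^{n-1})'(c_1)}=\mathcal J_t+O(\zeta),\qquad \frac{\partial_xf_s^n(x)}{(f_t^{n-1})'(c_1)}=(f_t''(c)+O(\zeta))(x-c).\tag{2.5}$$

*Proof.* The ratio in (2.3) equals $1$ for $k=1$. Suppose that it lies in $[1/2,2]$ for all indices up to $k$, throughout the convex region $\varepsilon\le2\eta/S_n$. We have $\sum1/D_j\lesssim1$ and
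$$\partial_sf_s^k(x)=(f_s^{k-1})'(f_sx)\sum_{j=1}^k\frac{v_s(f_s^{j-1}x)}{(f_s^{j-1})'(f_sx)}.\tag{2.6}$$
Hence $|\partial_sf_s^j|\lesssim D_j$ and $|\partial_xf_s^j|\lesssim D_j|x-c|$ for $j\le k$. Integrating from $(c,t)$ gives $|f_s^jx-c_j|\lesssim D_j\varepsilon$, so
$$f_s'(f_s^jx)/f_t'(c_j)=1+O(\varepsilon D_j/\delta_j).$$
If $k<n$ and $\eta$ is small, multiplying over $j\le k$ proves (2.3) for $k+1$.

For $k<n$ we have $D_k\varepsilon\le2\eta\delta_k$, which gives the last bound in (2.4). Next let $U=B(c,(\eta/S_n)^{1/2})$. Then $|f_t^kU|\asymp\eta D_k/S_n$ and $|f_t^{n-1}U|<1/K$. So (G2) gives the middle bound in (2.4) for $k<n$. For $k=n$, use $D_n\le\Lambda D_{n-1}$.

For (2.5), compare (2.6) term by term with $\mathcal J_t$. The numerators differ by $O(\varepsilon^{1/2}+\varepsilon S_n)=O(\zeta)$, the denominators are controlled by (2.3), and the tail of the series is $O(e^{-n/K})$. The second formula follows from (2.3) and Taylor's formula for $f_s'$. ∎

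The constants in (2.5) do not grow when $\eta$ decreases. So we may choose $\eta$ and $n_0$ such that, for $t\in\Delta_K$ and $n\ge n_0$, the lemma gives $|\partial_sf_s^n(x)|\asymp D_n$.

Fix a large $j_0$. For $j\ge j_0$, let $n(j)$ be maximal with $S_{n(j)}\le\eta4^j$, and let $\tau_j$ maximise $D_k$ over $1\le k\le n(j)$. By (G1), $n(j)\lesssim j$ and $\eta4^j<S_{n(j)+1}\le Kn(j)^3D_{\tau_j}$.

The *branches* are the intervals
$$Z_j^\pm=\{2^{-j-1}\le\pm(x-c)<2^{-j}\},\qquad j\ge j_0,$$
on which we set $\tau=\tau_j$, together with the two *outer* components of $I\setminus B(c,2^{-j_0})$, on which we set $\tau=1$. Put $F=f_t^\tau$. Then
$$\tau_j\lesssim j,\qquad D_{\tau_j}\gtrsim4^jj^{-3},\qquad |F'|\gtrsim2^jj^{-3}\ \text{ on }Z_j^\pm .\tag{2.7}$$
Let $\mathcal P$ be the transfer operator of $F$.

**Proposition 2.4 (Spectral properties).** *Assume (G1) and (G2) at $t$, and let $j_0$ be large.*

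1. *There is $\psi\in BV$ with $\psi\ge0$, $\mathcal P\psi=\psi$, $\int\tau\psi=1$ and $\psi\le\phi_t$. For small $r$, $\int_{B(c,r)}\psi\gtrsim r$.*
2. *For $g\in L^1$, the Cesàro means of $\mathcal L_t^ng$ converge in $L^1$ to $\phi_t\int g$. If $g\in BV$ and $\int g=0$, the series $\sum_n\mathcal L_t^ng$ is Cesàro summable in $L^1$.*
3. *Conditions (G5) and (G6) hold for some larger $K$.*

Statements of this kind are known [KN, Y, N]. Appendix A proves the form we need.

## 3. The Poisson equation

Let $t\in\Delta_K$ and let $A$ be continuous. Define
$$\Psi_t(g)=\sum_{n\ge0}\int A\,\mathcal L_t^n\Big(g-\int g\Big)dx$$
for those $g\in L^1$ for which the series is Cesàro summable. By Proposition 2.4(2) and telescoping, these $g$ form an $\mathcal L_t$-invariant vector space containing $BV$, and
$$\Psi_t(g)=\sum_{k=0}^{n-1}\int(A-R_A(t))\,\mathcal L_t^kg\,dx+\Psi_t(\mathcal L_t^ng).\tag{3.1}$$

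### 3.1. Basic bounds

Put $\mathcal N_m(g)=\inf_{\tilde g\in BV}\{\|g-\tilde g\|_1+e^{-m}\operatorname{Var}\tilde g\}$.

**Lemma 3.1.** *For $s,t\in\Delta_K$, real $m\ge1$ and $a_0=1/(K\log\Lambda)$,*
$$|\Psi_t(g)|\lesssim\|A\|_\infty\,(m\|g\|_1+e^{-m}\operatorname{Var}g),\tag{3.2}$$
$$|\Psi_t(g)|\lesssim\|A\|_\infty\sum_{m\ge1}\mathcal N_m(g),\tag{3.3}$$
$$|\Psi_s(g)-\Psi_t(g)|\lesssim\|A\|_{C^\theta}\,(\|g\|_1+|s-t|^{a_0}\operatorname{Var}g).\tag{3.4}$$

*Proof.* As in [K], bound the first $\lceil Km\rceil$ terms trivially and the others by (G5). This proves (3.2), for every partial sum of the series.

For (3.3), choose $g_i$ realising $\mathcal N_{2^i}(g)$ up to a factor $2$, and write $g=g_0+\sum_{i\ge1}(g_i-g_{i-1})$ in $L^1$. Apply (3.2) for partial sums to the $i$-th term, with $m=2^i$. The total is $O(\sum_i2^i\mathcal N_{2^i}(g))$, which suffices because $\mathcal N_m$ decreases in $m$.

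For (3.4), cut both series at $N=\lfloor\log^+(1/|s-t|)/\log\Lambda\rfloor$. The initial parts differ by at most $2\|A\|_{C^\theta}\|g\|_1\sum_{n<N}(\Lambda^n|s-t|)^\theta$, and (G5) bounds the tails. ∎

### 3.2. Oscillation on small intervals

**Proposition 3.2 (Key estimate).** *Let $t\in\Delta_K$ and $\|A\|_{C^\theta}\le1$. Let $J\subset I$ be an interval containing $c_k$ for some $k\ge0$. Suppose that $g\in BV$ vanishes outside $J$ and that*
$$\int g=0,\qquad |J|\operatorname{Var}g\le b,\qquad\|g\|_1\le\epsilon b,\qquad 0<\epsilon\le1 .$$
*Then $|\Psi_t(g)|\lesssim b\,\epsilon\log(e/\epsilon)\,\omega(|J|)$.*

*Proof.* Take $b=1$, drop the index $t$, and put $J_k=f^kJ$. We shall choose a large constant $L$, and then a large constant $d_0$. Let $d=\max(d_0,d(|J|))$. By (G2), there is a first $n\ge0$ with $|J_n|\ge e^{-L2^d}$, and $|J_k|\lesssim e^{-(n-k)/K}$ for $k<n$. Since $\int g=0$, identity (3.1) gives
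$$|\Psi(g)-\Psi(\mathcal L^ng)|\le\|g\|_1\sum_{k<n}|J_k|^\theta\lesssim\epsilon .$$
By (3.3), it remains to prove
$$\mathcal N_m(\mathcal L^ng)\lesssim\min\big(\epsilon,\ e^{-m/(C2^d)}\big).\tag{3.5}$$
The bound by $\epsilon$ is trivial. If $n=0$, the other bound follows from $\operatorname{Var}g\le e^{L2^d}$. So assume $n\ge1$, in which case $|J_n|\le\Lambda e^{-L2^d}$.

Let $T_n$ be the open interval of radius $e^{-2^d}$ centred at a postcritical point of $J_n$. By (G1), $T_n\subset(0,1)$. Let $T_k$ be the component of $f^{-1}(T_{k+1})$ containing $J_k$, so that $f(\partial T_k)\subset\partial T_{k+1}$. Let $0\le k_1<\dots<k_q<n$ be the times at which $c\in T_k$. Counting such times is the basic device of [NP].

*Step 1: $q\le d$.* Suppose $q\ge1$ and put $x_i=\log(1/|T_{k_i}|)$. By (G2), $x_i\ge2^d/K-O(1)\ge d^2$ for all $i$.

Both $c$ and $c_{k_{i+1}-k_i}$ belong to $T_{k_{i+1}}$. So (G1) gives $k_{i+1}-k_i\ge K^{-1/2}e^{x_{i+1}/2}$. By (G2) again,
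$$x_i\ge(n-k_i)/K-\log K\ge\exp(2\sqrt{x_{i+1}}).$$
Hence $\sqrt{x_1}\ge\exp^{\circ(q-1)}(d)$.

On the other hand, (G2) gives $|J|\le K|T_{k_1}|^{1/K}$, and $1/|J|\le\exp^{\circ d}(d)$. Thus $x_1\le K\log(K/|J|)<(\exp^{\circ d}(d))^2$. It follows that $q\le d$.

*Step 2: Distortion between folds.* Let $\chi_k$ be the space of $J_k$ in $T_k$. Then $\chi_n\ge e^{(L-2)2^d}$. Apply (2.1) to $J_k$ and to the shorter component of $T_k\setminus J_k$. This gives $\chi_{k+1}\lesssim\chi_k(1+\chi_k)$.

Therefore, pulling back through one diffeomorphic block and one fold turns a large space $\chi$ into a space at least $\kappa\sqrt\chi$, where $\kappa\in(0,1)$ depends only on the family. After $i$ such pullbacks the space is at least $\kappa^2\chi_n^{2^{-i}}\ge\kappa^2e^{L-2}$, by Step 1.

For large $L$, the Koebe principle thus applies to every block. So $f^n|_J$ is a composition of the $q$ maps $f:J_{k_i}\to J_{k_i+1}$ and of $q+1$ diffeomorphisms with distortion at most $4$.

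*Step 3: The set where the derivative is small.* We prove an analogue of the Remez inequality for polynomials of degree $2^q$. Let $\mathrm m_k$ be normalised Lebesgue measure on $J_k$. By (2.1),
$$|f'(x)|\gtrsim\frac{|J_{k+1}|}{|J_k|}\min\Big(1,\frac{|x-c|}{|J_k|}\Big),\qquad x\in J_k.\tag{3.6}$$
For $X\subset J_{k+1}$, treat separately the points with $|x-c|<\mathrm m_{k+1}(X)^{1/2}|J_k|$. Then (3.6) gives $\mathrm m_k(f^{-1}X)\lesssim\mathrm m_{k+1}(X)^{1/2}$. Combining this with Step 2, we get
$$\mathrm m_0(f^{-k_i}X)\lesssim\mathrm m_{k_i}(X)^{2^{1-i}},\qquad X\subset J_{k_i}.$$
The constant is independent of $i$, since it has the form $C^{1+1/2+1/4+\cdots}$.

Let $\alpha\ge1$ and $\alpha_i=\alpha2^{i-1}(q+1-i)$. Remove from $J$ the points such that $|f^{k_i}x-c|<e^{-\alpha_i}|J_{k_i}|$ for some $i$. Their $\mathrm m_0$-measure is $\lesssim\sum_ie^{-\alpha(q+1-i)}\lesssim e^{-\alpha}$. Since $\sum\alpha_i\le2^{q+1}\alpha$, the remaining points satisfy, by (3.6) and Step 2,
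$$|(f^n)'(x)|\ge C^{-q-1}e^{-2^{q+1}\alpha}\,|J_n|/|J|\ge e^{-C_1\alpha2^d}/|J| .$$

*Step 4: Conclusion.* Let $W=\{x\in J:|(f^n)'(x)|\ge e^{-C_1\alpha2^d}/|J|\}$. The map $f^n|_J$ has at most $2^q$ intervals of monotonicity, and $W$ meets each of them in an interval. By (2.2) and Step 3, there is $C_2\geq1$ with
$$\operatorname{Var}\mathcal L^n(1_Wg)\le e^{C_2\alpha2^d},\qquad\|\mathcal L^n(1_{J\setminus W}g)\|_1\lesssim e^{-\alpha}.$$
For $m\ge2C_22^d$, the choice $\alpha=m/(2C_22^d)$ proves (3.5). For smaller $m$, the bound by $\epsilon$ suffices. ∎

## 4. Upper bounds — Proof of Theorem 1.2

### 4.1. Reduction to the central interval

Fix $t\in\Delta_K$, with its induced map and the density $\psi$. Let $s\in\Delta_K$, with $h=|s-t|>0$ small. Put
$$Q=R_A(s)-R_A(t),\qquad u=\Psi_s-\Psi_t.$$
Choose an integer $M$ such that $r=2^{-M}$ satisfies $h^{1/2}\le r\le h^{1/3}$, and let $H=B(c,r)$.

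**Proposition 4.1 (Main decomposition).** *We have $|Q|\lesssim\|A\|_\infty h^{1/2}|\log h|$. If $\|A\|_{C^\theta}\le1$, then*
$$|Q-u(\psi1_H)|\lesssim r+\frac hr\log\Big(\frac{er^2}h\Big)\,\omega(h).\tag{4.1}$$

**Proposition 4.2 (The central interval).** *Let $\|A\|_{C^\theta}\le1$. If $g$ vanishes outside $H$, $\operatorname{Var}g\le1$ and $\|g\|_1\le\epsilon r$ with $0<\epsilon\le1$, then*
$$|u(g)|\lesssim r\,\epsilon\log(e/\epsilon)\,\omega(h).$$

*Proof of Theorem 1.2.* Use the sets of Proposition 2.2. It suffices to treat small $h$. Taking the supremum over continuous $A$ in the first bound of Proposition 4.1 gives (1.3). For (1.2), choose $h^{1/2}\le r<2h^{1/2}$. Then combine (4.1) with Proposition 4.2, applied to a constant multiple of $\psi1_H$ with $\epsilon=1$. ∎

### 4.2. The effect of parameter change: Proofs of Propositions 4.1 and 4.2

**Lemma 4.3 (One branch).** *Let $Z$ be a branch outside $H$. Let $g$ vanish outside $Z$, with $\operatorname{Var}g\lesssim1$. Then*
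$$u(g)-u(\mathcal Pg)=-Q\int\tau g+E(g),\tag{4.2}$$
*where $|E(g)|\lesssim\|A\|_\infty h|\log h|$ if $Z$ is outer. If $Z=Z_j^\pm$, then*
$$|E(g)|\lesssim h2^j\min\Big(\|A\|_\infty|\log h|,\ \ \|A\|_{C^\theta}\log\Big(\frac e{h4^j}\Big)\,\omega(h)\Big).$$

*Proof.* Write $\tau=\tau(Z)$ and $e_k=\mathcal L_s^kg-\mathcal L_t^kg$. Subtracting (3.1) at $t$ from (3.1) at $s$ gives (4.2), with
$$E(g)=\sum_{k<\tau}\int Ae_k+\Psi_s(e_\tau).$$

Let $Z=Z_j^\pm$. Since $j<M$, we have $h\le4^{-j}$. So Lemma 2.3 applies with $n=n(j)$ on $B(c,2^{-j})$, for every parameter $\sigma$ between $t$ and $s$. By (2.6), for $\varphi\in C^1$ and $k\le\tau$,
$$\partial_\sigma\int g\,\varphi\circ f_\sigma^k=\int gY\,(\varphi\circ f_\sigma^k)',\qquad Y=\sum_{i=1}^k\frac{v_\sigma\circ f_\sigma^{i-1}}{(f_\sigma^i)'}.$$
On $Z$, the $i$-th summand has supremum and variation $O(2^j/D_i)$. This follows from (2.3), the minimum principle, and the monotonicity of $f_\sigma^{i-1}|_Z$. Thus $\operatorname{Var}(gY)\lesssim2^j$. Integrating by parts, and then integrating over $\sigma$, we obtain
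$$\|e_k\|_1\lesssim h2^j.$$
Also, $\operatorname{Var}e_\tau\lesssim2^j/D_\tau\lesssim1$ by (2.2) and (2.7), and $\tau\lesssim|\log h|$. The bound involving $\|A\|_\infty$ now follows from (3.2) with $m=|\log h|$. The same argument with $k=1$ treats the outer branches.

For the other bound, note that $\int e_k=0$. By (2.4), $e_k$ vanishes outside $J_k=I\cap B(c_k,CD_k4^{-j})$. This interval contains $c_k(s)$, and $\sum_{k\le\tau}|J_k|^\theta\lesssim1$. Hence
$$\sum_{k<\tau}\Big|\int Ae_k\Big|\lesssim\|A\|_{C^\theta}h2^j.$$
Finally, $|J_\tau|\operatorname{Var}e_\tau\lesssim2^{-j}$. By (2.7), $|J_\tau|\gtrsim j^{-3}$, so $|J_\tau|\ge h$. Apply Proposition 3.2 at the parameter $s$ to $e_\tau$, with $b=C2^{-j}$ and $\epsilon=h4^j$. ∎

*Proof of Proposition 4.1.* Sum (4.2) for $g=\psi1_Z$ over the finitely many branches outside $H$. Since $\mathcal P\psi=\psi$, we obtain the exact identity
$$Q\int_{I\setminus H}\tau\psi=u(\psi1_H)-u(\mathcal P(\psi1_H))+\sum_ZE(\psi1_Z).\tag{4.3}$$
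By (2.2) and (2.7),
$$\int_{I\setminus H}\tau\psi=1-O(Mr),\qquad\|\mathcal P(\psi1_H)\|_1\lesssim r,\qquad\operatorname{Var}\mathcal P(\psi1_H)\lesssim M^3r .$$

First take $r\asymp h^{1/2}$. By (3.2) with $m=|\log h|$, and by Lemma 4.3, each of the three terms on the right of (4.3) is $O(\|A\|_\infty h^{1/2}|\log h|)$. This is the first claim.

Now let $r$ be general and $\|A\|_{C^\theta}\le1$. The first claim gives $|Q|Mr\lesssim r$. By (3.4), $|u(\mathcal P(\psi1_H))|\lesssim r$. By Lemma 4.3, the last sum in (4.3) is at most a constant times
$$h|\log h|+\omega(h)\sum_{j<M}h2^j\log\frac e{h4^j}\lesssim\frac hr\log\Big(\frac{er^2}h\Big)\,\omega(h).$$
This proves (4.1). ∎

*Proof of Proposition 4.2.* The branch $Z=Z_{M-1}^+$ is adjacent to $H$ and has length $r$. As above, $|u(\mathcal P1_Z)|\lesssim r$ and $|Q|\int_Z\tau\lesssim r$. So Lemma 4.3 gives $|u(1_Z)|\lesssim r\omega(h)$.

Put $\beta=r^{-1}\int g$, so that $|\beta|\le\epsilon$. Proposition 3.2 applies to $g-\beta1_Z$ at both $s$ and $t$, with $J=B(c,2r)$ and $b=12r$. Adding $\beta u(1_Z)$ proves the claim. ∎

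## 5. Lower bounds at typical parameters — Proof of Theorem 1.3

We need two properties of typical critical orbits. They are in the spirit of the recurrence estimates of [AM1], and are proved in Appendix B.

**Proposition 5.1 (Separation).** *For almost every $t\in\Delta_K$ there is $C$ such that, for all large $n$, we have $|c_j-c_k|\ge e^{-Cn}$ whenever $1\le k<j\le n$. In particular, $c$ is not preperiodic.*

**Proposition 5.2 (Hitting a target with a large image).** *For almost every $t\in\Delta_K$ the following holds. Let $y$ be $c$ or a periodic point in $\operatorname{supp}\mu_t$. There is $L$ such that, for every small $\ell>0$, some $2\le n\le\ell^{-6}$ satisfies $0<|c_n-y|<\ell$ and $S_n\le LD_n$.*

Fix $t$ satisfying both conclusions.

### 5.1. Hölder observables: Proof of Theorem 1.3(a)

As in [Th] and [BBS, Section 5], we exploit mass which stays near a repelling periodic orbit. Here the effect is amplified by $d$ successive folds.

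Normalise $\|A\|_{C^\theta}\le1$. Let $p$ belong to the given orbit, let $P$ be its period, and let $p_s$ be its continuation. Put
$$\lambda=|(f_t^P)'(p)|>1,\qquad a=\sum_{i<P}\big(A(f_t^ip)-R_A(t)\big)\ne0,\qquad\gamma=|f_t''(c)|/2 .$$
A small number $w_0>0$ will be fixed at the end. Implied constants may depend on $A$ and $p$, but not on $w_0$ or $d$. The symbol $o(\cdot)$ refers to $d\to\infty$ with $w_0$ fixed, uniformly in the other variables.

*Step 1: The scales.* Put $r_0=e^{-3^d}$, $y_0=p$, and $y_i=c$ for $i\ge1$. For $i=1,\dots,d$, use Proposition 5.2 to choose $n_i$, and then define $r_i$, so that
$$n_i\le r_{i-1}^{-12},\qquad 0<|c_{n_i}-y_{i-1}|<r_{i-1}^2,\qquad S_{n_i}\le LD_{n_i},\qquad\gamma D_{n_i}r_i^2=r_{i-1}.$$
As $d\to\infty$ we have $n_1\to\infty$, so $r_1\le r_0^{1/2}$. For $i\ge2$, condition (G1) gives $n_i\ge K^{-1/2}/r_{i-1}$, and hence $r_i\le r_{i-1}^2$. In particular all $r_i$ are at most $r_0^{1/2}$, and $\min_in_i\to\infty$.

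Put $x_i=\log(1/r_i)$. Since $D_{n_i}\le\Lambda^{n_i}$, we have $x_i\le e^{13x_{i-1}}$, and so $x_i^2\le\exp(x_{i-1}^2)$. Therefore
$$x_d^2\le\exp^{\circ d}(9^d)\le\exp^{\circ(d+2)}(d).$$

Let $h_d=w_0\gamma r_d^2/|\mathcal J_t|$. Consider $s\in\Delta_K$ with $\mathcal J_t(s-t)<0$ and $h=|s-t|\in[h_d,2h_d]$. Put
$$w=|\mathcal J_t|h/(\gamma r_d^2)\in[w_0,2w_0].$$
For large $d$ we have $1/h\le\exp(x_d^2)$, and thus
$$\omega(h)\le2^{d+3}.\tag{5.1}$$
Choose $r=2^{-M}\in(r_d/4,r_d/2]$. Then $h\asymp w_0r^2$, so Section 4 applies to $H=B(c,r)$. Let $H^*=\{x\in H:|x-c|\ge r_d/d\}$. By Proposition 4.2 and (5.1),
$$u(\psi1_{H\setminus H^*})=o(2^dr).\tag{5.2}$$

*Step 2: Passing through the folds.* Let $\sigma\in\{s,t\}$, and put $w_s=w$ and $w_t=0$. For $x\in H^*$, define $z_d=x$ and $z_{i-1}=f_\sigma^{n_i}(z_i)$. Set $\xi_i=|z_i-c|/r_i$ for $i\ge1$, and $\xi_0=|z_0-p_\sigma|/r_0$.

If $\xi_i\le1$, then $((z_i-c)^2+h)S_{n_i}\lesssim r_{i-1}=o(1)$, so Lemma 2.3 applies. Integrate (2.5) from $(c,t)$ to $(z_i,\sigma)$. The two contributions have the same sign, by our choice of the sign of $s-t$. Dividing by $r_{i-1}$ gives
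$$\xi_{i-1}=(1+o(1))\big(\xi_i^2+w_\sigma r_d^2/r_i^2\big)+O(r_0^{1/2}).$$
For $1\le i<d$ we have $r_d/r_i\le r_0^{1/2}$. Also $r_0^{1/2}=o((2d)^{-2^d})$.

Starting from $1/d\le\xi_d\le1/2$, downward induction now gives $2(2d)^{-2^{d-i}}\le\xi_i\le1/2$, together with
$$\xi_{d-1}=(1+o(1))(\xi_d^2+w_\sigma),\qquad\xi_{i-1}=(1+o(1))\,\xi_i^2\quad(1\le i<d).$$
Consequently
$$\log\xi_0=2^{d-1}\big(\log(\xi_d^2+w_\sigma)+o(1)\big).\tag{5.3}$$

Let $N=n_1+\dots+n_d$. By (2.3), $|(f_\sigma^{n_i})'(z_i)|\asymp\xi_ir_{i-1}/r_i$. Since $\xi_i\ge\xi_{i-1}/(2\xi_i)$ for $i<d$, the product telescopes, and
$$|(f_\sigma^N)'(x)|\ge C^{-d}\,|z_0-p_\sigma|/r.\tag{5.4}$$

*Step 3: Leaving the periodic orbit.* Fix a small $\rho>0$ such that $f_\sigma^P$ is uniformly expanding on $B(p_\sigma,\rho)$. Let $\nu_\sigma(x)$ be the first $k$ with $|f_\sigma^{Pk}z_0-p_\sigma|\ge\rho$. The multiplier of $p_\sigma$ has modulus $\lambda+O(h)$, and $h\le e^{-3^d}$. Bounded distortion near $p_\sigma$ therefore gives
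$$\nu_\sigma=\frac{3^d-\log\xi_0}{\log\lambda}+O(1)\lesssim3^d,\qquad|(f_\sigma^{P\nu_\sigma})'(z_0)|\asymp\frac1{|z_0-p_\sigma|}.\tag{5.5}$$

On each component of $H^*$, the point $z_0$ depends monotonically on $x$ and avoids $p_\sigma$. So the level sets of $\nu_\sigma$ divide $H^*$ into $O(3^d)$ intervals. Put
$$g_\sigma=\sum_k\mathcal L_\sigma^{N+Pk}\big(\psi1_{H^*\cap\{\nu_\sigma=k\}}\big).$$
Then $\|g_\sigma\|_1\lesssim r$. By (2.2), (5.4) and (5.5), $\operatorname{Var}g_\sigma\le C^dr$. Hence (3.2) gives $|\Psi_\sigma(g_\sigma)|\lesssim dr$.

Next we claim that
$$\sum_{k<N+P\nu_\sigma(x)}\big(A(f_\sigma^kx)-R_A(\sigma)\big)=\Sigma+a\,\nu_\sigma(x)+O(d),\tag{5.6}$$
where $\Sigma=\sum_{i=1}^d\sum_{k=0}^{n_i-1}(A(c_k)-R_A(t))$ depends on neither $x$ nor $\sigma$.

Indeed, $n_i\lesssim|\log h|$ by (G1), so $N+P\nu_\sigma\lesssim|\log h|^2$. By Proposition 4.1, replacing $R_A(\sigma)$ by $R_A(t)$ costs $o(1)$. By (2.4), replacing the orbit of $z_i$ by the critical orbit of $f_t$ costs $O(1)$ in each of the $d$ blocks. During the last $P\nu_\sigma$ iterates, the distances to the orbit of $p_\sigma$ decay geometrically backwards in time. These iterates contribute $a\nu_\sigma+O(1+3^dh^\theta)$. This proves (5.6).

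*Step 4: Conclusion.* Apply (3.1) on each level set of $\nu_\sigma$, and subtract the results for $\sigma=s$ and $\sigma=t$. By (5.6), (5.5) and (5.3),
$$\begin{aligned}u(\psi1_{H^*})&=a\int_{H^*}\psi\,(\nu_s-\nu_t)\,dx+O(dr)\\&=-\frac{a\,2^{d-1}}{\log\lambda}\int_{H^*}\psi\log\Big(1+\frac w{\xi_d^2}\Big)dx+o(2^dr).\end{aligned}$$
The logarithm is positive, and it is at least $\log2$ where $\xi_d\le\sqrt w$. By Proposition 2.4(1), the last integral is $\gtrsim\sqrt w\,r_d\asymp h^{1/2}$ for large $d$. Together with (4.1), (5.1) and (5.2), this gives
$$|Q|\ge2^dh^{1/2}\big(\kappa_1-C\sqrt{w_0}\log(1/w_0)-o(1)\big),$$
where $\kappa_1>0$ and $C$ are independent of $w_0$. Fix $w_0$ small, then take $d$ large, and use (5.1). ∎

### 5.2. Densities: Proof of Theorem 1.3(b)

The density $\phi_t$ has a square root singularity, or spike, at each $c_k$; see [R2, BBS]. We show that a constant multiple of $|\log h|$ of the displaced spikes each contribute a multiple of $h^{1/2}$, where $h=|s-t|$.

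Let $n=\lfloor\beta|\log h|\rfloor$. By Proposition 5.1 and (G1), we can fix $\beta>0$ such that, for small $h$,
$$|c_j-c_k|\ge h^{1/4}\quad(1\le k<j\le n),\qquad\max\Big(S_n,\max_{j\le n}D_j\Big)\le h^{-1/4}.$$
Lemma 2.3 gives $|c_j(s)-c_j|\lesssim h^{3/4}$ and $D_j(s)\asymp D_j$ for $j\le n$. For $n_0\le j\le n$, it also gives $|c_j(s)-c_j|\asymp D_jh$.

Let $\epsilon>0$ be small. For $n_0\le k\le n/(2K\log\Lambda)$, put $V_k=B(c_k,\epsilon D_kh)$. These intervals are disjoint, and $D_k\le e^{n/(2K)}$. By (2.4), $f_t^{-k}V_k$ contains a ball centred at $c$ of radius $\asymp(\epsilon h)^{1/2}$. Invariance and Proposition 2.4(1) yield
$$\mu_t(V_k)\gtrsim(\epsilon h)^{1/2}.$$

Now integrate (G6) for the parameter $s$ over $V_k$. Consider separately the term $j=k$, the other terms with $j\le n$, and the terms with $j>n$. They give, respectively,
$$\mu_s(V_k)\lesssim\epsilon h^{1/2}+h^{3/4-1/8}+e^{-n/(2K)}(D_kh)^{1/2}=(\epsilon+o(1))\,h^{1/2}\qquad(h\to0).$$
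For small fixed $\epsilon$, it follows that $\mu_t(V_k)-\mu_s(V_k)\gtrsim h^{1/2}$. Summing over $k$ proves the claim. ∎

## Appendix A. Spectral properties: Proof of Proposition 2.4

We combine bounded variation estimates for an induced map, as in [ALV], with an operator renewal equation, as in [Sa]. We drop the index $t$.

*Expansion.* Let $\rho=2^{-j_0}$, and suppose that the orbit of $x$ first enters $B(c,\rho)$ at time $n\ge0$. Pull back $T_n=B(c,3\rho)$ along this orbit, obtaining intervals $T_k$. If $c\in T_k$ for some $k<n$, then $|T_k|\ge\rho$ and $\delta_{n-k}<3\rho$. So $n-k\ge(3K\rho)^{-1/2}$, which contradicts (G2) for small $\rho$.

Thus $f^n:T_0\to T_n$ is a diffeomorphism. The Koebe principle and (G2) give
$$|(f^n)'(x)|\gtrsim\rho/|T_0|\gtrsim\rho^{1-1/K}e^{n/K}.$$
The constants here and in (2.7) are independent of $j_0$. Hence $|(F^{n+1})'(x)|\ge e^{(n+1)/K}$ if $j_0$ is large. Using Mañé's theorem for a final orbit segment outside $B(c,\rho)$, we obtain $\inf|(F^m)'|\to\infty$.

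*Quasicompactness.* Define
$$\mathcal P(z)g=\sum_Zz^{\tau(Z)}\mathcal L^{\tau(Z)}(1_Zg),\qquad\mathcal Q(z)g=\sum_{k\ge0}z^k\mathcal L^k(1_{\{\tau>k\}}g).$$
By (2.2) and (2.7), both are holomorphic on a disc of radius greater than $1$, as operators $BV\to BV$ and $BV\to L^1$ respectively.

On each branch $Z$ of $F^m$, write $1_Zg=1_Z(g-g_Z)+g_Z1_Z$, where $g_Z$ is the mean of $g$ on $Z$. We have $\sum_Z\operatorname{Var}(1_Z(g-g_Z))\le3\operatorname{Var}g$. Also $\sum_Z\sup_Z|(F^m)'|^{-1}<\infty$, by (2.7) and the chain rule. By (2.2), for $|z|\le1$ the operator $\mathcal P(z)^m$ is therefore the sum of an operator of norm at most $6/\inf|(F^m)'|$ and a norm convergent series of rank one operators. So the essential spectral radius of $\mathcal P(z)$ is less than $1$.

Truncating that series also gives $\operatorname{Var}\mathcal P^mg\le\frac12\operatorname{Var}g+C\|g\|_1$ for some $m$. By Helly's theorem, the Cesàro means of $\mathcal P^n1$ accumulate on a nonzero fixed point $\psi\ge0$ in $BV$. Normalise it by $\int\tau\psi=1$.

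*Renewal.* Telescoping gives $(1-z\mathcal L)\mathcal Q(z)=1-\mathcal P(z)$. In particular $\phi=\mathcal Q(1)\psi\ge\psi$. By the analytic Fredholm theorem,
$$\sum_{n\ge0}z^n\mathcal L^n=\mathcal Q(z)(1-\mathcal P(z))^{-1}:BV\to L^1$$
extends meromorphically beyond the closed unit disc. Its norm is at most $(1-|z|)^{-1}$ inside the disc, so its poles on the unit circle are simple. Hence there are $\epsilon>0$ and finitely many distinct $\zeta_i$ of modulus one such that
$$\mathcal L^n=\sum_i\zeta_i^n\Pi_i+O(e^{-\epsilon n})\qquad\text{as operators }BV\to L^1 .$$

Since $\Pi_ig$ is the Cesàro limit of $\zeta_i^{-n}\mathcal L^ng$, we have $\|\Pi_ig\|_1\le\|g\|_1$. For $\zeta_i=1$ this limit is $\mathcal L$-invariant, so it equals $\phi\int g$ by uniqueness of $\mu$. Summing geometric series proves (G5) and assertion (2) on $BV$. The convergence of the Cesàro means extends to $L^1$ by density.

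*Bounds on the densities.* For $k\ge1$, the set $\{\tau>k\}$ lies in $U_k=\{(x-c)^2\le\eta/S_{k+1}\}$. On $U_k$, Lemma 2.3 gives
$$|(f^k)'(x)|\asymp D_k|x-c|\gtrsim(D_k|f^kx-c_k|)^{1/2}.$$
Since $\psi$ is bounded, $\phi=\mathcal Q(1)\psi$ satisfies (G6). The term $k=0$ is absorbed by the term $j=1$.

The function $\psi$ is bounded below on some open interval. This interval contains a point $x$ with $f^nx=c$ for some $n$, and $(f^n)'(x)\ne0$ because $c$ is not periodic. Thus $\phi\ge\mathcal L^n\psi\gtrsim1$ near $c$.

By (2.4) and (G1), $f^kU_k$ meets $B(c,r)$ only if $k\ge(2Kr)^{-1/2}$. Since $|U_k|$ decays exponentially, $\int_{B(c,r)}(\phi-\psi)=o(r)$. This completes the proof of (1). ∎

## Appendix B. Typical critical orbits

*Proof of Proposition 5.1.* Fix an integer $m$ with $e^{m/K}\ge2\Lambda$. Let $n$ be large, $k\le n$ and $mn\le j\le(m+1)n$. For $t\in\Delta_K$, Lemma 2.3 gives $|\partial_s(c_j(s)-c_k(s))|\ge1$ when $|s-t|\le e^{-Cn}$, for a suitable $C$.

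The set $\Delta_K$ is covered by $O(e^{Cn})$ such intervals. So the set of $t\in\Delta_K$ with $|c_j-c_k|<e^{-2Cn}$ has measure $O(e^{-Cn})$. By the Borel–Cantelli lemma, almost every $t\in\Delta_K$ avoids all these sets for large $n$.

Given $k<j\le n$, choose $j'\in[mn,(m+1)n]$ congruent to $k$ modulo $j-k$. The triangle inequality gives
$$e^{-2Cn}\le|c_{j'}-c_k|\le j'\Lambda^{j'}|c_j-c_k|,$$
and the claim follows. ∎

*Proof of Proposition 5.2.* Until the last paragraph, all constants are uniform over $\Delta_K$.

*Step 1: Times with large images.* Let $t\in\Delta_K$ and
$$b_j=\log|f_t'(c_j)|-\log^+\frac1{K\delta_j}\le\log\Lambda.$$
Call $n$ *hyperbolic* if $\sum_{j=i}^{n-1}b_j\ge(n-i)/K$ for all $1\le i<n$. By (G3) and the Pliss lemma, there are $\gtrsim N$ hyperbolic times up to $N$, for all large $N$.

At a hyperbolic time, $D_n/D_i\ge e^{(n-i)/K}\max(1,1/(K\delta_i))$ for all $i<n$. Hence $S_n\asymp D_n$, and $D_n$ grows geometrically along hyperbolic times. The intervals
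$$W_n=[t+\eta/(2S_n),\ t+\eta/S_n],\qquad n\text{ hyperbolic},$$
therefore have bounded overlap.

Let $n$ be a large hyperbolic time. By Lemma 2.3, $s\mapsto c_n(s)$ has derivative of size $\asymp D_n$ on $W_n$. So its image $V$ has length at least a constant $\rho_0>0$. Also $S_n(s)\lesssim D_n(s)$ on $W_n$.

*Step 2: Covering a neighbourhood of $c$.* The preimages of $c$ are dense, and they persist under perturbation because $c$ is not periodic. By compactness of $\Delta_K$, there is $k_0$ such that the middle third of $V$ contains a point $x_0$ with $f_t^kx_0=c$ and $k\le k_0$. For $j<k$,
$$|f_t^jx_0-c|\ge\Lambda^{-k_0}\delta_{k-j}\gtrsim1.$$

Hence there are constants $\rho_1,\rho>0$ such that, for large $n$ and all $s\in W_n$, the interval $V'=B(x_0,\rho_1)\subset V$ has two properties. Its iterates $f_s^jV'$, $j<k$, stay a definite distance from $c$. Its endpoints are sent by $f_s^k$ to opposite sides of $B(c,2\rho)$.

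On the interval $\{s\in W_n:c_n(s)\in V'\}$, the map $s\mapsto c_{n+k}(s)$ thus covers $B(c,2\rho)$ and has Lipschitz constant $O(D_n)$. There we also have $S_{n+k}(s)<LD_{n+k}(s)$, for a constant $L$.

*Step 3: The measure estimate.* For $y\in B(c,\rho)$ and small $\ell$, let $X$ be the set of $t\in\Delta_K$ for which no $2\le n\le\ell^{-4}$ satisfies both $|c_n-y|<\ell$ and $S_n<LD_n$. This set is closed. We estimate it with the Marcinkiewicz integral.

Let $t\in X$. By Step 2, for every large hyperbolic time $n\le\ell^{-4}-k_0$, the interval $W_n$ contains an interval of length $\gtrsim\ell|W_n|$ disjoint from $X$. Summing over these times, we obtain
$$\int_{\mathcal E}\frac{\operatorname{dist}(s,X)}{(s-t)^2}\,ds\gtrsim\ell^{-4}\cdot\ell^2 .$$
For fixed $s$, the integral of the same function over $t\in X$ is at most $2$. By Fubini's theorem, $|X|\lesssim\ell^2$.

Let $\ell=2^{-i}$, let $y$ range over an $\ell$-net of $B(c,\rho)$, and apply the Borel–Cantelli lemma. We conclude that, for almost every $t\in\Delta_K$, all small $\ell$ and all $y\in B(c,\rho)$, some $2\le n\le\ell^{-5}$ satisfies $|c_n-y|<\ell$ and $S_n\le LD_n$. This settles the case $y=c$.

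Finally, let $y\in\operatorname{supp}\mu_t$ be periodic. Choose $y'\in B(c,\rho)$ and $k$ with $f_t^ky'=y$. By Proposition 5.1 we may assume that $c$ is not preperiodic. Then the orbit of $y'$ avoids $c$, and no $c_n$ equals $y$. Apply the preceding paragraph to $y'$ with radius $\Lambda^{-k}\ell$, and iterate $k$ more times. This changes $L$ by a factor independent of $\ell$. ∎
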